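# A TRACE ON COMPLETELY BOUNDED MAPS AND THE SQUARE PROBLEM FOR PREDUALS OF FACTORS

Claude

*Autonomous unpublished manuscript*

We construct a trace on the algebra of normal completely bounded maps of any II₁ factor which has only trivial self-embeddings. We use it to show that the predual of such a factor is not completely isomorphic to its square, and that its complete isomorphism class determines the factor among all factors. We conclude with a comparison to earlier results.

**1. Introduction.** In the isomorphic theory of von Neumann algebras, very different factors often turn out to have the same linear structure. Christensen and Sinclair [4] proved that all infinite-dimensional injective factors with separable predual are completely isomorphic, and Arias [2] obtained the same conclusion for the free group factors. For preduals, Haagerup, Rosenthal and Sukochev [10] showed that the free group factors give a single complete isomorphism class, and so do the injective factors of type III$_\lambda$, $0<\lambda\le1$. The main tool for such results is Pełczyński's decomposition method, which requires a space to absorb copies of itself. This raises Banach's square problem for preduals:

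*Is the predual $M_*$ of every infinite-dimensional factor completely isomorphic to $M_*\oplus M_*$?*

The answer is positive for infinite factors and for II₁ factors with nontrivial fundamental group. A related question is whether the complete isomorphism class of the predual of a II₁ factor can determine the factor. The usual invariants, such as approximation properties, cannot decide either question, because they do not distinguish $M$ from its amplifications $M^t$. As far as we know, both questions have remained open.

The purpose of this paper is to answer them. We consider II₁ factors all of whose embeddings into their own amplifications are trivial; such factors were constructed by Popa and Vaes [18]. For each of them we prove the following.

*The space $M_*$ is not completely isomorphic to its square. The spaces $(M^t)_*$, $t>0$, are pairwise not completely isomorphic. If $N$ is any factor and $N_*$ is completely isomorphic to $M_*$, then $N$ is $*$-isomorphic to $M$.*

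The obstruction is a real-valued dimension, equal to $t^2$ on $(M^t)_*$. It comes from the functional which assigns to a completely bounded map $S$ the mean of $\tau(S(u)u^*)$ over the unitary group. Most of the work goes into proving that this functional is a trace. The difficulty is that completely bounded maps on a noninjective factor need not be combinations of completely positive maps, so that the theory of bimodules does not apply to them directly.

Section 2 deals with this difficulty for arbitrary II₁ factors. We define a product of two maps as a limit of finite averages. The product satisfies an estimate in $L_{2/3}$, and after a change of density it yields a bimodule of finite right dimension. In Section 3 we deduce a Parseval formula, the trace property and the results stated above. In Section 4 we discuss related work and the origin of the techniques.

We stress that the results concern preduals and complete isomorphisms. The corresponding questions for Banach space isomorphisms are not decided here.

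**2. Definitions and general results.** Let $M$ and $N$ be II₁ factors with separable preduals, and let $\tau$ denote the normalized trace of either. We refer to [1] for amplifications and bimodules. Embeddings are unital normal $*$-homomorphisms, and $M_n\otimes M$ carries the trace $\mathrm{Tr}\otimes\tau$. We use Hölder's inequality in the spaces $L_p$, $p>0$, and the subadditivity of $\|\cdot\|_p^p$ for $p\le 1$ (see [5]). In particular, on $L_1(N)$,
$$\|x\|_{2/3}\le\|x\|_1,\qquad \|x+y\|_{2/3}\le\sqrt2\,(\|x\|_{2/3}+\|y\|_{2/3}).$$

Let $G$ be the unitary group of $M$, regarded as a discrete group, and let $\mathcal P$ be the set of finitely supported probabilities on $G$. We write $\nu\mu$ for the law of $vu$, where $v$ and $u$ are independent with laws $\nu$ and $\mu$. We shall need three classical results.

(a) (Ryll-Nardzewski; see [7].) *A group of linear isometries of a Banach space has a fixed point in every nonempty invariant weakly compact convex set. The weakly almost periodic functions on $G$ form a translation invariant $C^*$-algebra $\mathrm{WAP}(G)$, which has a unique two-sided invariant mean $m$. The constant $m(F)$ is a uniform limit of convex combinations of left translates of $F$, and also of right translates.*

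We write $m_uF(u)$ for $m(F)$. Coefficients of unitary representations belong to $\mathrm{WAP}(G)$, and $m_u\langle\pi(u)\xi,\eta\rangle=\langle P\xi,\eta\rangle$, where $P$ is the projection onto the invariant vectors. Since $M$ is a factor,
$$m_u\,\tau(aubu^*)=\tau(a)\tau(b),\qquad a,b\in M.\tag{2.1}$$

(b) (Grothendieck; see [16], Theorem 5.1.) *If the finite submatrices of a kernel $k$ on $I\times J$ are uniformly bounded Schur multipliers, then $k(i,j)=\langle\eta(j),\xi(i)\rangle$ for two bounded families in a Hilbert space.*

(c) (Dixmier; see [1].) *For $b\in M$, the scalar $\tau(b)1$ lies in the norm closed convex hull of $\{ubu^*:u\in G\}$.*

DEFINITION 2.1. For $p\in\{1,\infty\}$, we denote by $\mathcal C_p$ the space of linear maps $R:M\to L_p(N)$ such that
$$\|R\|_{(p)}=\sup_n\|\mathrm{id}_{M_n}\otimes R\|_{L_p\to L_p}<\infty .$$

Thus $\mathcal C_\infty$ consists of the completely bounded maps from $M$ to $N$. A map between preduals is completely bounded exactly when its adjoint is. If $S:N\to M$ is normal and completely bounded, we define $S^\dagger$ by
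$$\tau(y\,S^\dagger(x)^*)=\tau(S(y)x^*),\qquad x\in M,\ y\in N.$$
By duality, $S\mapsto S^\dagger$ is a bijection onto $\mathcal C_1$, and $\|S^\dagger\|_{(1)}=\|S\|_{cb}$. Both classes are stable under the operations
$$R\mapsto pR(q\,\cdot\,r)s,\qquad p,s\in N,\quad q,r\in M.\tag{2.2}$$

LEMMA 2.1. *Let $T\in\mathcal C_1$ and $\Phi\in\mathcal C_\infty$. Let $I$ be the set of triples $i=(x,x',y)$ of contractions, with $x,x'\in M$ and $y\in N$. There are bounded families $(\xi(i))_{i\in I}$ and $(\eta(u))_{u\in G}$ in a Hilbert space such that*
$$k(i,u):=\tau\big(y\,T(xu)\Phi(x'u)^*\big)=\langle\eta(u),\xi(i)\rangle .$$

PROOF. Take $n$ triples $(x_i,x_i',y_i)$, unitaries $u_1,\dots,u_n$, unit vectors $\alpha,\beta\in\mathbb C^n$ and a contraction $[c_{ij}]\in M_n$. Put
$$X=[\alpha_i\beta_j\,x_iu_j],\qquad X'=[c_{ij}\,x_i'u_j].$$
These matrices are obtained from scalar matrices by multiplying on both sides by diagonal contractions. Hence $\|X\|_1\le1$ and $\|X'\|_\infty\le1$. With $D=\mathrm{diag}(y_i)$, we have
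$$\sum_{i,j}\alpha_i\beta_j\overline{c_{ij}}\,k(i,u_j)=(\mathrm{Tr}\otimes\tau)\Big(D\,(\mathrm{id}\otimes T)(X)\,\big((\mathrm{id}\otimes\Phi)(X')\big)^*\Big).$$
The modulus of this number is at most $\|T\|_{(1)}\|\Phi\|_{(\infty)}$, so (b) applies. □

In particular, the function $F(u)=\tau(yT(xu)\Phi(u)^*)$ belongs to $\mathrm{WAP}(G)$. Indeed, for contractions $x,y$ we have $F(vu)=k((xv,v,y),u)$, so the translates of $F$ lie in a continuous linear image of a Hilbert ball.

For $\mu\in\mathcal P$ we set
$$B_\mu(x,x')=\int T(xu)\Phi(x'u)^*\,d\mu(u)\in L_1(N).$$

PROPOSITION 2.2. *There is a unique $\Lambda\in\mathcal C_1$ such that*
$$\tau(y\Lambda(x))=m_u\,\tau\big(yT(xu)\Phi(u)^*\big),\qquad x\in M,\ y\in N.\tag{2.3}$$
*Moreover, there is a sequence $(\mu_n)$ in $\mathcal P$ such that, for every sequence $(\nu_n)$ in $\mathcal P$, the measures $\lambda_n=\nu_n\mu_n$ satisfy*
$$\sup_{\|x\|,\|x'\|\le1}\|B_{\lambda_n}(x,x')-\Lambda(xx'^*)\|_1\to0.\tag{2.4}$$
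*If $T\in\mathcal C_1\cap\mathcal C_\infty$, then $\Lambda\in\mathcal C_1\cap\mathcal C_\infty$.*

PROOF. Let $Z$ be the Banach space of bounded sesquilinear maps $M\times M\to L_1(N)$. The group $G$ acts isometrically on $Z$ by $(v\cdot B)(x,x')=B(xv,x'v)$, and $v\cdot B_{\delta_u}=B_{\delta_{vu}}$. By Lemma 2.1, for finite sums,
$$\Big\|\sum_u c_uB_{\delta_u}\Big\|_Z\le C\,\Big\|\sum_u c_u\eta(u)\Big\|.$$
Hence the closed convex hull of the orbit $\{B_{\delta_u}\}$ is weakly compact. By (a), it contains a fixed point $B$, which is the norm limit of a sequence $B_{\mu_n}$. Since $B$ is fixed, $\|B_{\nu\mu_n}-B\|_Z\le\|B_{\mu_n}-B\|_Z$ for all $\nu\in\mathcal P$.

Put $\Lambda=B(\cdot,1)$. Invariance gives $B(x,x')=\Lambda(xx'^*)$ for unitary $x'$, and therefore for all $x'$. This proves (2.4). For the function $F$ considered above, $\int F(vu)\,d\mu_n(u)$ converges to $\tau(y\Lambda(x))$ uniformly in $v$. This proves (2.3), which determines $\Lambda$.

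Finally, $B_\mu(\cdot,1)$ is an average of maps of the form (2.2), so $\|B_\mu(\cdot,1)\|_{(p)}\le\|T\|_{(p)}\|\Phi\|_{(\infty)}$. These bounds pass to pointwise limits in $L_1$. □

We write $\Lambda=T*\Phi$. The next definition isolates a property that such products have, although $T$ and $\Phi$ need not.

DEFINITION 2.2. A linear map $\Gamma:M\to L_1(N)$ is *concentrated* if, for every $\delta>0$, there are a constant $C$ and linear maps $\Gamma_0,\Gamma_1$ with $\Gamma=\Gamma_0+\Gamma_1$ such that, for all $x,\alpha,\beta\in M$,
$$\|\Gamma_0(\alpha\beta^*)\|_{2/3}\le C\|\alpha\|_1\|\beta\|_2,\qquad\|\Gamma_1(x)\|_1\le\delta\|x\|_1 .$$

The concentrated maps form a vector space, stable under (2.2) and under limits for $\|\cdot\|_{(1)}$. By Hölder's inequality, the identity of $M$ is concentrated.

LEMMA 2.3. *The map $\Lambda=T*\Phi$ is concentrated.*

PROOF. Let $\mu=\sum_jt_j\delta_{u_j}$, and consider the rows
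$$R=\big(\sqrt{t_j}\,T(\alpha u_j)\big)_j,\qquad R'=\big(\sqrt{t_j}\,\Phi(\beta u_j)\big)_j,$$
so that $B_\mu(\alpha,\beta)=RR'^*$. The row $X=(\sqrt{t_j}\,\alpha u_j)_j$ satisfies $XX^*=\alpha\alpha^*$. Hence $\|R\|_1\le\|T\|_{(1)}\|\alpha\|_1$. Applying $\Phi$ to a column, we obtain
$$\|R'\|_2^2=\tau\Big(\sum_jt_j\Phi(\beta u_j)^*\Phi(\beta u_j)\Big)\le\|\Phi\|_{(\infty)}^2\,\Big\|\int u^*\beta^*\beta u\,d\mu(u)\Big\|.$$
By (c), we can choose $\nu_n$ such that $\int v^*\beta^*\beta v\,d\nu_n(v)\to\|\beta\|_2^2\,1$ in norm. The same convergence then holds for $\lambda_n=\nu_n\mu_n$. Hölder's inequality and (2.4) give
$$\|\Lambda(\alpha\beta^*)\|_{2/3}\le\|T\|_{(1)}\|\Phi\|_{(\infty)}\|\alpha\|_1\|\beta\|_2.\qquad\square$$

A change of density turns the product into a bounded map.

LEMMA 2.4. *There is a positive $\rho\in N$ with trivial kernel such that $\rho\,(T*\Phi)\in\mathcal C_\infty$.*

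PROOF. For $\mu_n=\sum_jt_j\delta_{u_j}$, write $B_{\mu_n}(1,x^*)=R_nK_n(x)$. Here $R_n$ is the row $(\sqrt{t_j}\,T(u_j))_j$ and $K_n(x)$ is the column $(\sqrt{t_j}\,\Phi(x^*u_j)^*)_j$. As above, $\|R_n\|_1\le\|T\|_{(1)}$.

The map $K_n$ is the composition of the complete isometry $x\mapsto(\sqrt{t_j}\,u_j^*x)_j$ with the entrywise application of $z\mapsto\Phi(z^*)^*$. Thus $\|K_n\|_{cb}\le\|\Phi\|_{(\infty)}$. Put $\rho_n=(1+R_nR_n^*)^{-1}$. Since $\|\rho_nR_n\|_\infty\le1$, the map $x\mapsto\rho_nB_{\mu_n}(1,x^*)$ has completely bounded norm at most $\|\Phi\|_{(\infty)}$.

Along a subsequence, $\rho_n$ converges weak$^*$ to some $\rho\ge0$. By (2.4), $\rho_nB_{\mu_n}(1,x^*)$ then converges weakly in $L_1$ to $\rho\Lambda(x)$. The unit ball of $M_k\otimes N$ is weakly closed in $L_1$, so $\rho\Lambda\in\mathcal C_\infty$.

Let $e\ne0$ be a projection in $N$. The spectral projection of $R_nR_n^*$ for $[0,K^2]$ has trace at least $1-\|T\|_{(1)}/K$. Therefore
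$$\tau(\rho_ne)\ge(1+K^2)^{-1}\big(\tau(e)-\|T\|_{(1)}/K\big).$$
For large $K$ the right-hand side is positive, and it does not depend on $n$. Hence $\rho e\neq0$. □

We now show that a concentrated map cannot vanish on average. The idea is to test it on elements of small rank built from many independent unitaries.

LEMMA 2.5. *Let $\Gamma\in\mathcal C_1\cap\mathcal C_\infty$ be concentrated. If $m_u\|\Gamma(u)\|_2^2=0$, then $\Gamma=0$.*

PROOF. Fix $x\in G$, a projection $f\neq0$ in $M$ and an integer $n$. By (a) and (c), there are $\mu,\nu\in\mathcal P$ such that
$$\sup_{v\in G}\int\|\Gamma(vu)\|_2^2\,d\mu(u)\le n^{-4},\qquad\Big\|\int vfv^*\,d\nu(v)-\tau(f)1\Big\|\le n^{-1/2}.$$
For $i\le n$, take $u_i$ with law $\mu$, $v_i$ with law $\nu$ and uniform signs $\varepsilon_i$, all independent. Set
$$w_i=u_i^*v_i,\qquad g=n^{-1/2}\sum_i\varepsilon_iw_i,\qquad D=\frac1n\sum_iw_ifw_i^*.$$
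Then $\mathbb E\|gf\|_2^2=\tau(f)$, and
$$\mathbb E\|D-\tau(f)1\|_1\le\mathbb E\|D-\mathbb ED\|_2+\|\mathbb ED-\tau(f)1\|\le2n^{-1/2}.$$

For $i\ne j$, we have $xw_ifw_j^*=(xw_ifv_j^*)u_j$. Since $f$ is the average of the unitaries $1$ and $2f-1$, the element in parentheses is the average of two unitaries independent of $u_j$. Thus $\mathbb E\|\Gamma(xw_ifw_j^*)\|_1\le n^{-2}$. Expanding $gfg^*$, we find
$$\mathbb E\|\Gamma(xgfg^*)-\tau(f)\Gamma(x)\|_1\le2\|\Gamma\|_{(1)}n^{-1/2}+n^{-1}.\tag{2.5}$$

Now decompose $\Gamma$ as in Definition 2.2, and take $\alpha=xgf$ and $\beta=gf$. Since $\|\alpha\|_1\le\tau(f)^{1/2}\|gf\|_2$,
$$\mathbb E\|\Gamma_0(xgfg^*)\|_{2/3}\le C\tau(f)^{3/2},\qquad\mathbb E\|\Gamma_1(xgfg^*)\|_1\le\delta\,\tau(f).$$
We combine these bounds with (2.5), let $n\to\infty$ and divide by $\tau(f)$. The result is
$$\|\Gamma(x)\|_{2/3}\le\sqrt2\,\big(C\tau(f)^{1/2}+\delta\big).$$
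Letting first $\tau(f)\to0$ and then $\delta\to0$ gives $\Gamma(x)=0$. The unitaries span $M$. □

Recall that a normal completely positive map $\Theta:M\to N$ has an associated $M$–$N$ bimodule $H_\Theta$. There is a bounded right $N$-linear map $L:L_2(N)\to H_\Theta$ with $L^*xL=\Theta(x)$, and the vector $\xi=L1$ generates $H_\Theta$ as a bimodule.

THEOREM 2.6. *Let $\Gamma\in\mathcal C_1\cap\mathcal C_\infty$ be concentrated and nonzero. Then $\Theta=\Gamma*\Gamma$ is normal and completely positive, and $H_\Theta$ contains a nonzero sub-bimodule of finite right dimension. In particular, $M$ embeds into $N^t$ for some $t>0$.*

PROOF. By Proposition 2.2, $\Theta\in\mathcal C_1\cap\mathcal C_\infty$. By (2.4), each matrix $[\Theta(x_ix_j^*)]$ is a limit of positive matrices, so $\Theta$ is completely positive. It is normal because it is continuous for $\|\cdot\|_1$.

Lemma 2.5 gives $\tau(\Theta(1))=m_u\|\Gamma(u)\|_2^2>0$. Thus $\Theta$ is nonzero, and it is concentrated by Lemma 2.3. A second application of Lemma 2.5 gives
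$$m_u\|\Theta(u)\|_2^2>0.\tag{2.6}$$

Let $\mathcal B$ be the commutant of the right action of $N$ on $H_\Theta$, with its canonical semifinite trace $\mathrm{Tr}$. The operator $Q=LL^*$ has finite trace, and $\mathrm{Tr}(uQu^*Q)=\|\Theta(u)\|_2^2$. Let $Q_0\ge0$ be the orthogonal projection of $Q$ onto the vectors of $L_2(\mathcal B)$ invariant under conjugation by $G$. By (2.6), $Q_0\ne0$.

For small $\varepsilon>0$, the projection $1_{[\varepsilon,\infty)}(Q_0)$ is therefore nonzero, has finite trace $t$ and commutes with $M$. Its range is the required sub-bimodule, and the left action on it is an embedding $M\to N^t$. □

COROLLARY 2.7. *If $\mathrm{id}_M=S\Phi$, where $\Phi:M\to N$ and $S:N\to M$ are normal and completely bounded, then $M$ embeds into an amplification of $N$.*

PROOF. For $\Lambda=S^\dagger*\Phi$, formula (2.3) gives $\tau(\Lambda(1))=1$. Take $\rho$ as in Lemma 2.4 and apply Theorem 2.6 to $\rho\Lambda$. □

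**3. The square problem and rigidity of preduals.** We now use the classes $\mathcal C_p$ with $N=M$, and we make the following assumption.

ASSUMPTION 3.1. *If $\theta:M\to M^t$ is an embedding, then $t$ is an integer and $\theta$ is unitarily conjugate to the map $x\mapsto1\otimes x$ from $M$ into $M_t(\mathbb C)\otimes M$.*

Popa and Vaes [18] proved that *there exist II₁ factors with separable predual which satisfy Assumption 3.1*. This is all that we use from their work.

The assumption says that every $M$–$M$ bimodule of finite right dimension is a multiple of $L_2(M)$. In this form it is invariant under Morita equivalence, so it passes to all amplifications of $M$.

DEFINITION 3.1. The *coefficients* of a map $R\in\mathcal C_1\cup\mathcal C_\infty$ are the numbers
$$\widehat R(a,b)=m_u\,\tau\big(aR(u)bu^*\big),\qquad a,b\in M.$$
We put $\mathrm{tr}(R)=\widehat R(1,1)$.

The means exist by Lemma 2.1, applied to $R$ and a two-sided multiplication. For $R'=pR(q\,\cdot\,r)s$, we have
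$$\widehat{R'}(a,b)=\widehat R(qap,sbr).\tag{3.1}$$
This follows from the invariance of $m$ when $q,r$ are unitary, and from linearity in general. By (2.1), the map $x\mapsto cxd$ has coefficients $\tau(ac)\tau(db)$.

Let $\mathcal M=M\,\overline\otimes\,M^{op}$, with trace $\tilde\tau$. Fix an orthonormal basis $(z_k)$ of $L_2(M)$ consisting of self-adjoint elements of $M$, and write $\widehat R_{jk}=\widehat R(z_j,z_k)$.

LEMMA 3.1. *For $R\in\mathcal C_1\cup\mathcal C_\infty$, there is a unique $\sigma(R)\in L_2(\mathcal M)$ such that*
$$\widehat R(a,b)=\tilde\tau\big((a\otimes b^{op})\sigma(R)\big).$$
*If $S$ is normal and completely bounded, then $\widehat{S^\dagger}(a,b)=\overline{\widehat S(a^*,b^*)}$.*

PROOF. For $R\in\mathcal C_\infty$, the Cauchy–Schwarz inequality and (2.1) give
$$\Big|\sum_i\widehat R(a_i,b_i)\Big|^2\le\|R\|^2\,m_u\Big\|\sum_ib_iu^*a_i\Big\|_2^2=\|R\|^2\,\Big\|\sum_ia_i\otimes b_i^{op}\Big\|_2^2 .$$
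This proves the first assertion for $\mathcal C_\infty$. Next, $\widehat{S^\dagger}(a,b)$ is the complex conjugate of $m_u\tau(S(a^*ub^*)u^*)$, which equals $\widehat S(a^*,b^*)$ by (3.1). This proves the second assertion, and with it the first one for $\mathcal C_1$. □

LEMMA 3.2. *For $T\in\mathcal C_1$ and $\Phi\in\mathcal C_\infty$,*
$$\widehat{T*\Phi}(a,b)=\sum_k\widehat T(a,z_k)\,\overline{\widehat\Phi(b^*,z_k)}.\tag{3.2}$$

PROOF. The function $F_k(u)=\tau(\Phi(u)^*buz_k)$ belongs to $\mathrm{WAP}(G)$ and has mean $\overline{\widehat\Phi(b^*,z_k)}$. Applying (a) successively to $F_1,\dots,F_n$, we find $\nu_n\in\mathcal P$ such that
$$\Big|\int F_k(vu)\,d\nu_n(v)-m(F_k)\Big|\le\frac1n,\qquad u\in G,\ k\le n.$$
Let $\lambda_n=\nu_n\mu_n$ and $y_n=\int\Phi(u)^*bu\,d\lambda_n(u)$. The sequence $(y_n)$ is bounded and $\tau(y_nz_k)\to m(F_k)$. Hence $y_n$ converges weakly in $L_2(M)$ to $\sum_km(F_k)z_k$.

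By (3.1), the coefficient of $B_{\lambda_n}(\cdot,1)$ at $(a,b)$ is $\widehat T(a,y_n)$. It converges to the left-hand side of (3.2), because the convergence in (2.4) is uniform. It converges to the right-hand side, because $\widehat T(a,\cdot)$ is continuous on $L_2(M)$. □

The following Parseval formula is the step which requires Assumption 3.1.

PROPOSITION 3.3. *For $T\in\mathcal C_1$ and $\Phi\in\mathcal C_\infty$,*
$$m_u\,\tau\big(T(u)\Phi(u)^*\big)=\sum_{j,k}\widehat T_{jk}\,\overline{\widehat\Phi_{jk}}.\tag{3.3}$$

PROOF. We first show that *a concentrated map $\Gamma\in\mathcal C_1\cap\mathcal C_\infty$ with $\widehat\Gamma=0$ is zero*.

Suppose that $\Gamma\neq0$, and let $\Theta=\Gamma*\Gamma$. By Theorem 2.6 and Assumption 3.1, $H_\Theta$ contains a copy of $L_2(M)$. So the projection $P$ onto the central vectors of $H_\Theta$ is nonzero. On the other hand, $\widehat\Theta=0$ by Lemma 3.2. For $b\in M$, this gives
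$$\|P(\xi b)\|^2=m_u\langle u\xi bu^*,\xi b\rangle=\widehat\Theta(b^*,b)=0.$$
Since $P(a\xi b)=P(\xi ba)$ and $\xi$ generates $H_\Theta$, we get $P=0$, a contradiction.

Now let $\Lambda=T*\Phi$. Define $c_k,d_k\in L_2(M)$ by
$$\tau(ac_k)=\widehat T(a,z_k),\qquad\tau(d_kb)=\overline{\widehat\Phi(b^*,z_k)}.$$
By Lemma 3.1, $\sum_k(\|c_k\|_2^2+\|d_k\|_2^2)<\infty$. Choose $1\le\gamma_k\uparrow\infty$ so slowly that
$$h=\sum_k\gamma_k\,(c_kc_k^*+c_k^*c_k+d_kd_k^*+d_k^*d_k)$$
belongs to $L_1(M)$. For $K>0$, let $e=1_{[0,K]}(h)$, $c_k'=ec_ke$ and $d_k'=ed_ke$, and put
$$J(x)=\sum_kc_k'\,x\,d_k'.$$

The sums over $k\ge n$ of $c_k'c_k'^*$, $c_k'^*c_k'$, $d_k'd_k'^*$ and $d_k'^*d_k'$ are all at most $ehe/\gamma_n\le K/\gamma_n$. Recall that the completely bounded norm of $x\mapsto\sum a_kxb_k$ is at most $\|\sum a_ka_k^*\|^{1/2}\|\sum b_k^*b_k\|^{1/2}$. Applying this to the tails of $J$ and to their adjoints, we see that the series converges for both $\|\cdot\|_{(\infty)}$ and $\|\cdot\|_{(1)}$. In particular, $J$ is concentrated.

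By (3.1) and (3.2), the concentrated map
$$\Delta(x)=e\Lambda(exe)e-J(x)$$
has zero coefficients. Lemma 2.4, applied to $e\Lambda=(eT)*\Phi$, provides a positive $\rho$ with trivial kernel such that $\rho\Delta\in\mathcal C_1\cap\mathcal C_\infty$. The map $\rho\Delta$ is still concentrated and has zero coefficients. By the first part of the proof it vanishes, and so $\Delta=0$.

Evaluating at $x=1$ gives $\tau(e\Lambda(e)e)=\sum_k\tau(ec_ked_k)$. The $k$th term is bounded in modulus by $\|c_k\|_2\|d_k\|_2$, and $e\uparrow1$ as $K\to\infty$. Therefore $\tau(\Lambda(1))=\sum_k\tau(c_kd_k)$, which is (3.3). □

We denote by $CB_\sigma(M)$ the algebra of normal completely bounded maps on $M$.

THEOREM 3.4. *Under Assumption 3.1, for all $S,\Phi\in CB_\sigma(M)$,*
$$\sigma(S\Phi)=\sigma(S)\sigma(\Phi),\qquad\mathrm{tr}(S\Phi)=\mathrm{tr}(\Phi S).$$
*Moreover, $\mathrm{tr}(E)\ge0$ for every idempotent $E\in CB_\sigma(M)$.*

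PROOF. By Proposition 3.3 and Lemma 3.1,
$$\mathrm{tr}(S\Phi)=\overline{m_u\,\tau\big(S^\dagger(u)\Phi(u)^*\big)}=\sum_{j,k}\widehat S_{jk}\widehat\Phi_{jk}=\tilde\tau\big(\sigma(S)\sigma(\Phi)\big).$$
This expression is symmetric in $S$ and $\Phi$. Now replace $S$ by $aS(\cdot)b$. By (3.1), this replaces $\sigma(S)$ by $(a\otimes b^{op})\sigma(S)$, so that
$$\widehat{S\Phi}(a,b)=\tilde\tau\big((a\otimes b^{op})\sigma(S)\sigma(\Phi)\big).$$
Hence $\sigma(S\Phi)=\sigma(S)\sigma(\Phi)$ in $L_1(\mathcal M)$.

If $E$ is idempotent, so is $q=\sigma(E)$. Its left support $p$ satisfies $pq=q$ and $qp=p$. Thus $\mathrm{tr}(E)=\tilde\tau(q)=\tilde\tau(p)\ge0$. □

We can now solve the square problem.

THEOREM 3.5. *Let $M$ satisfy Assumption 3.1, and let $s_1,\dots,s_k$ and $t_1,\dots,t_l$ be positive numbers. If $\bigoplus_i(M^{s_i})_*$ is completely isomorphic to a completely complemented subspace of $\bigoplus_j(M^{t_j})_*$, then*
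$$\sum_is_i^2\le\sum_jt_j^2 .$$
*In particular, $M_*$ is not completely isomorphic to $M_*\oplus M_*$, and the spaces $(M^t)_*$, $t>0$, are pairwise not completely isomorphic.*

PROOF. Choose an integer $n\ge\max(\sum s_i,\sum t_j)$. We work in the factor $M^n$, which satisfies Assumption 3.1, with its normalized trace. Take orthogonal projections $p_i$ of traces $s_i/n$ and orthogonal projections $q_j$ of traces $t_j/n$. The idempotents
$$E(x)=\sum_ip_ixp_i,\qquad F(x)=\sum_jq_jxq_j$$
have ranges $\bigoplus M^{s_i}$ and $\bigoplus M^{t_j}$. By (2.1), $\mathrm{tr}(E)=n^{-2}\sum s_i^2$ and $\mathrm{tr}(F)=n^{-2}\sum t_j^2$.

Dualizing the hypothesis, we obtain $A,B\in CB_\sigma(M^n)$ with $A=FAE$, $B=EBF$ and $BA=E$. Then $F-AB$ is idempotent, and Theorem 3.4 gives
$$\mathrm{tr}(E)=\mathrm{tr}(BA)=\mathrm{tr}(AB)\le\mathrm{tr}(F).\qquad\square$$

THEOREM 3.6. *Let $M$ satisfy Assumption 3.1 and let $N$ be a factor of any type. If $N_*$ is completely isomorphic to $M_*$, then $N$ is $*$-isomorphic to $M$.*

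PROOF. The factor $N$ is infinite-dimensional and has separable predual. Suppose that it is infinite. Then $N\cong M_2\otimes N$, so $N_*\oplus N_*$ is completely complemented in $N_*$. The same then holds for $M_*$, contrary to Theorem 3.5. Thus $N$ is of type II₁.

Corollary 2.7, applied in both directions, gives embeddings $M\to N^s$ and $N\to M^r$. Amplifying the second one, we obtain inclusions $M\subset N^s\subset M^{rs}$. By Assumption 3.1, after a unitary conjugation they take the form
$$1\otimes M\subset N^s\subset M_k\otimes M .$$
Since $M$ is a factor, every such intermediate von Neumann algebra equals $D\otimes M$ for a unital $*$-subalgebra $D$ of $M_k$ (see [6]). Here $D$ must be a factor, hence a full matrix algebra. It follows that $N\cong M^t$ for some $t>0$, and $t=1$ by Theorem 3.5. □

REMARK 3.1. The operator space $M_*$ is not primary. Indeed, let $E(x)=pxp$, where $p$ is a projection of trace $1/2$. Then $\mathrm{tr}(E)=1/4$ and $\mathrm{tr}(\mathrm{id}-E)=3/4$. By the trace property, neither of the corresponding summands of $M_*$ is completely isomorphic to $M_*$.

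EXAMPLE 3.1. Some restriction on the self-embeddings is necessary. Suppose that a II₁ factor $N$ embeds into $N^t$ for some $t<1$, as happens when its fundamental group is nontrivial. By iteration, $N$ embeds into corners of arbitrarily small trace. Hence $\ell_\infty(N)$ sits in $N$ as the range of a normal completely contractive projection. So $N_*$ is completely isomorphic to $\ell_1(N_*)\oplus Y$ for some $Y$, and therefore to $N_*\oplus N_*$.

**4. A comparison with other results.** The first infinite-dimensional Banach spaces not isomorphic to their squares were found by Bessaga and Pełczyński [3] and by Semadeni [20]. Oikhberg and Ricard [15] constructed operator spaces with very few completely bounded maps. In our case there are many such maps. The algebra $CB_\sigma(M)$ contains a unital copy of $M$, so it has no nonzero finite-dimensional representation, and the trace of Theorem 3.4 takes every value in $[0,1]$ on idempotents.

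The closest earlier rigidity theorem that we know is due to Ricard and Roydor [19]: von Neumann algebras whose completely bounded distance is sufficiently close to $1$ are $*$-isomorphic. Their result holds for general algebras but requires small distortion. Theorem 3.6 concerns a special class of factors and allows arbitrary distortion. Other known results distinguish the types of von Neumann algebras. For instance, finite and infinite algebras are separated in [10], and Huang and Sukochev [11] separate type III algebras from semifinite ones. Results of this kind do not distinguish a II₁ factor from its amplifications.

Several ingredients of the proof have earlier sources. The passage from a completely bounded map to the Schur multiplier associated with $\tau(S(u)u^*)$ is due to Haagerup [8], and Lemma 2.1 is a version of his argument for two maps. The invariant mean on completely bounded multipliers was used by Haagerup, Knudby and de Laat [9]. Lemma 2.4 is a change of density in the spirit of Nikishin [14] and Mémin [13]. The last step of Theorem 2.6 is the averaging argument behind Popa's intertwining theorem [17]. Finally, $\sigma(S)$ plays the role of the diagonal part of an operator on commutative $L_1$, studied by Kalton [12]. The steps which connect these ingredients are the $L_{2/3}$ estimate of Lemma 2.3 and its use in Lemma 2.5.

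The method has two limitations. Complete boundedness is what makes the invariant mean available, so we do not know whether $M_*$ can be isomorphic to its square merely as a Banach space. Normality is needed to define $S^\dagger$, so our theorems say nothing about complete isomorphisms between the algebras which are not weak$^*$ continuous.
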